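# Collapse without symmetry for the Zakharov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every negative-energy solution of the three-dimensional scalar Zakharov system blows up in finite or infinite time. The data are arbitrary in the energy space, with no symmetry or decay assumption. This removes the radial hypothesis from Merle's 1996 theorem, and the result extends to the sharp ground-state threshold. We also prove explicit symmetry-free criteria for the vector and electrostatic Zakharov systems. The main step is a rigidity theorem: a coherent solution in the collapse region would have to travel faster than sound, and a supersonic positive source must radiate. In two dimensions, on the plane and on tori, we prove a symmetry-free criterion for blow-up in finite time when the mass is slightly above the ground-state mass.

## 1. Introduction

The Zakharov system [Za] is

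$$
iu_t=Au+\Pi(nu),\qquad n_t+\operatorname{div}v=0,\qquad v_t+\nabla(n+|u|^2)=0. \tag{1}
$$

Here $n$ is real and $v$ is a real curl-free field. We consider its three standard forms.

- **Scalar:** $u$ is $\mathbb C$-valued, $A=-\Delta$ and $\Pi=1$.
- **Vector:** $u$ is $\mathbb C^3$-valued, $A=-\nabla\operatorname{div}+\alpha\operatorname{curl}\operatorname{curl}$ with $\alpha\ge1$, and $\Pi=1$.
- **Electrostatic:** $u$ is a $\mathbb C^3$-valued gradient field, $A=-\Delta$ and $\Pi=\nabla\Delta^{-1}\operatorname{div}$.

The energy space $\mathcal E$ consists of the triples $U=(u,n,v)\in H^1\times L^2\times L^2$ with $\Pi u=u$ and $\operatorname{curl}v=0$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and real inner product of $L^2$, and set

$$
\rho=|u|^2,\qquad j_k=\operatorname{Im}(\bar u\cdot\partial_ku),\qquad p=j+nv,\qquad K=\langle Au,u\rangle\ge\|\nabla u\|^2 .
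$$

The conserved quantities are the mass $M=\int\rho$, the momentum $P=\int p$, and the energy

$$
H=K+\langle n,\rho\rangle+\tfrac12\|n\|^2+\tfrac12\|v\|^2
=K-\tfrac12\|\rho\|^2+\tfrac12\|n+\rho\|^2+\tfrac12\|v\|^2. \tag{2}
$$

Let $Q_d$ be the positive radial ground state of $-\Delta Q+Q=Q^3$ in $\mathbb R^d$, and let $M_d=\|Q_d\|^2$.

### Previous results

The system was introduced to explain the collapse of Langmuir waves, and negative energy is expected to force collapse. The known general criteria require radial symmetry.

- Merle [Me] proved that radial negative-energy solutions of the scalar system on $\mathbb R^2$ and $\mathbb R^3$ blow up in finite or infinite time.
- Guo, Nakanishi and Wang [GNW] extended this to radial solutions below the ground state in $\mathbb R^3$. Guo and Nakanishi [GN2] went slightly above the ground state.
- Liu [Li] recently proved that radial negative-energy solutions blow up in finite time.

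The extension of Merle's theorem to non-radial solutions and to the vector system is stated as an open question in [CCS, Remark 2.2].

Particular blow-up solutions were constructed on $\mathbb R^2$ by Glangetas and Merle [GM], on $\mathbb T^2$ by Kishimoto and Maeda [KM], and on $\mathbb R^3$ by Yin [Yi]. Ghoul, Liu and Masmoudi [GLM] proved non-radial stability of the small-parameter Glangetas–Merle solutions. On two-dimensional tori, Wang [Wa] proved global existence for $M<M_2$ with $u\in H^s$, $s>1/2$, and constructed rough blow-up solutions for $s<1/2$. To our knowledge, no open subset of $\mathcal E(\mathbb R^3)$ was known to produce unbounded solutions.

### New results

Let $(T_-,T_+)$ be the maximal lifespan. We say that a solution *blows up or grows up* forward in time if either $T_+<\infty$, in which case $\|\nabla u(t)\|\to\infty$, or $T_+=\infty$ and

$$
\lim_{T\to\infty}\ \inf_{t\ge0}\ \sup_{t\le s\le t+T}\|\nabla u(s)\|=\infty. \tag{3}
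$$

The backward notion is analogous. The symmetry $U(t)\mapsto(\bar u,n,-v)(-t)$ lets us treat only positive times.

**Theorem 1.** *Consider the scalar system on $\mathbb R^3$. If the data in $\mathcal E$ satisfy*

$$
MH<M_3^2,\qquad M\|\nabla u_0\|^2>3M_3^2, \tag{4}
$$

*then the solution blows up or grows up in both time directions. In particular, this holds for every solution with $H<0$.*

The threshold is sharp. The standing wave $(e^{it}Q_3,-Q_3^2,0)$ gives equality in both conditions. If $MH<M_3^2$ and the second condition fails, the solution is global and bounded, by (8) below. Thus Theorem 1 determines exactly which solutions below the ground state are bounded.

**Theorem 2.** *Consider the vector system with any $\alpha\ge1$, or the electrostatic system, on $\mathbb R^3$. Suppose that the data in $\mathcal E$ satisfy one of the conditions*

$$
\text{(a)}\quad H<-\tfrac9{64}M,\qquad\qquad\text{(b)}\quad H<0\ \text{ and }\ M\le\sqrt3\,M_3 .
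$$

*Then the solution blows up or grows up in both time directions.*

**Theorem 3.** *Consider the scalar system on $\Omega$, where $\Omega$ is $\mathbb R^2$ or a rectangular two-dimensional torus. There are $\varepsilon_*,C_*>0$, depending only on $\Omega$, with the following property. If the data in $\mathcal E$ satisfy $M_2<M\le M_2+\varepsilon_*$ and*

$$
H\le-C_*(M-M_2)\quad\text{on the plane},\qquad H\le-C_*\quad\text{on a torus},
$$

*then both $T_+$ and $T_-$ are finite.*

For every mass in this range, the energy condition holds for sufficiently concentrated multiples of $Q_2$ (cut off on the torus) with $n=-|u|^2$ and $v=0$. On a torus, $H<0$ alone does not suffice, as the solutions $(ae^{ia^2t},-a^2,0)$ show. Liu [Li] mentions unpublished notes on blow-up near the critical mass, which we have not seen.

We do not exclude infinite-time growth for non-radial solutions in three dimensions. Theorem 2 also leaves open the range $M>\sqrt3M_3$, $-\frac9{64}M\le H<0$.

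### Method

Without symmetry, the virial identity must be centred on a moving point $y(t)$. This creates the term $\dot y\cdot P$, and there is no Galilean invariance to remove it.

For Theorems 1 and 2 we first reduce to a solution that is precompact modulo translations, as Holmer and Roudenko [HR] did for NLS. We then show that $\dot y\cdot P$ can balance the virial identity only if the motion is uniformly supersonic. Finally, we rule out supersonic motion by testing the acoustic equations against a free wave that is nonnegative outside the light cone. This step uses $\rho\ge0$ and does not involve $A$ or $\Pi$.

Related rigidity arguments appear in Candy–Nakanishi [CN], on the scattering side in four dimensions, and in [Pa, IN], which use a virial identity orthogonal to the momentum. That identity gives an alternative final step for the scalar system with $H<0$, but it loses its sign for the vector operators.

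For Theorem 3 we choose $y(t)$ so that $\dot y$ is almost parallel to the acoustic momentum. This gives the dangerous term a favourable sign and allows us to use Liu's shrinking-radius argument [Li].

## 2. Local theory and the momentum identity

Sections 2–5 concern $\mathbb R^3$. The following proposition is known for the scalar system. The appendix proves it for all three models.

**Proposition 4.** *Each datum in $\mathcal E$ has a unique maximal solution $U\in C_t\mathcal E$ with $u\in L^{8/3}_{t,\mathrm{loc}}W^{1,4}$. The local existence time depends only on the norm of the datum, and $M$ and $H$ are conserved.*

*Moreover, let $U_k$ be solutions that are uniformly bounded in $\mathcal E$ on intervals $[-T_k,T_k]$ with $T_k\to\infty$. If $U_k(0)\rightharpoonup U(0)$, then the solution $U$ is global and $U_k(t)\rightharpoonup U(t)$ for every $t$.*

By (2) and Sobolev's inequality, upper bounds on $M$, $H$ and $K$ bound the full energy norm.

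Let $X$ be a real vector field, bounded with all its derivatives. Put $\Lambda_X=X\cdot\nabla+\frac12\operatorname{div}X$, which is skew-adjoint. Then

$$
\begin{aligned}
\frac d{dt}\int X\cdot p={}&\langle[A,\Lambda_X]u,u\rangle-2\langle nu,(1-\Pi)\Lambda_Xu\rangle\\
&+\int\Big(\nabla X:v\otimes v+\operatorname{div}X\,\big(n\rho+\tfrac12n^2-\tfrac12|v|^2\big)\Big).
\end{aligned}\tag{5}
$$

In the scalar case this is Merle's identity [Me]. To prove it, note that

$$
\frac d{dt}\int X\cdot j=2\langle Au+\Pi(nu),\Lambda_Xu\rangle,\qquad 2\langle nu,\Lambda_Xu\rangle=\int n\operatorname{div}(X\rho).
$$

Since $v$ is curl-free,

$$
\frac d{dt}\int nX\cdot v=\int\Big(\nabla X:v\otimes v+\tfrac12\operatorname{div}X\,(n^2-|v|^2)-nX\cdot\nabla\rho\Big).
$$

Adding these gives (5). The computation is justified by mollifying the solution in space: since $W^{1,4}\subset L^\infty$, the sources $nu$ and $\nabla\rho$ belong to $L^1_{t,\mathrm{loc}}L^2$.

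Constant fields $X$ give conservation of $P$. If $X$ depends on $t$ in a Lipschitz way, one adds $\int\partial_tX\cdot p$ to (5). For $A=-\Delta$,

$$
\langle[A,\Lambda_X]u,u\rangle=2\operatorname{Re}\int\partial_kX_l\,\partial_k\bar u\cdot\partial_lu-\tfrac12\int\rho\,\Delta\operatorname{div}X. \tag{6}
$$

## 3. Reduction to a compact solution

Let $m>0$ be the mass of the given solution, and put $e=M_3^2/m$. We have $\|\nabla Q_3\|^2=3M_3$ and $\|Q_3^2\|^2=4M_3$. The sharp Gagliardo–Nirenberg inequality [We], applied to $|u|$, therefore gives

$$
\|\rho\|^2\le4e\,(K/3e)^{3/2}\qquad\text{whenever }M\le m. \tag{7}
$$

Set $G=K-\frac34\|\rho\|^2$. By (2) and (7),

$$
M\le m,\quad K\le3e\quad\Longrightarrow\quad G\ge0,\quad H\ge K/3. \tag{8}
$$

For $\omega\ge0$ and $0\le h<e$, define

$$
\mathcal W=\{U\in\mathcal E:\ M\le m,\ \ H+\omega M\le h,\ \ K>3e\}.
$$

This set is invariant under the flow, because $K=3e$ would force $H\ge e$. On $\mathcal W$,

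$$
G\le\tfrac32H-\tfrac12K\le-\tfrac32(e-h). \tag{9}
$$

Let $H_0$ be the energy of the given solution. We choose the parameters as follows:

- for Theorem 1, $\omega=0$ and $h=\max(H_0,0)$;
- for Theorem 2, $\omega=-H_0/m>0$ and $h=0$.

In both cases the solution lies in $\mathcal W$. Here (8) shows that negative energy implies $K>3e$, and hence also implies (4).

Suppose that the conclusion of the theorem fails. Then, for some $B$, the solution satisfies $K\le B$ on arbitrarily long time intervals. Let $\mathcal A$ be the set of solutions in $\mathcal W$ that are defined on all of $\mathbb R$ and satisfy $\sup_tK\le B$.

**Lemma 5.** *Let $U_k$ be solutions in $\mathcal W$ with $K\le B$ on $[-T_k,T_k]$, where $T_k\to\infty$. Along a subsequence, there are points $x_k$ and a solution $U\in\mathcal A$ such that $U_k(0,\cdot+x_k)\rightharpoonup U(0)$.*

*Proof.* Apply the $H^1$ profile decomposition [HK] to $|u_k(0)|$, and take a diagonal subsequence. We obtain at most countably many sequences $x_k^i$, with $|x_k^i-x_k^{i'}|\to\infty$ for $i\ne i'$, such that

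$$
U_k(0,\cdot+x_k^i)\rightharpoonup U^i,\qquad \|\rho_k(0)\|^2\to\sum_i\|\rho^i\|^2 .
$$

By Rellich's theorem, $\rho_k(0,\cdot+x_k^i)\to\rho^i=|u^i|^2$ in $L^2_{\rm loc}$.

Consider each of the quantities $M$, $K$, $\|n+\rho\|^2$ and $\|v\|^2$. Weak lower semicontinuity on large disjoint balls shows that its sum over the profiles is at most its lower limit along the sequence. By (2) and (9),

$$
\sum_iM(U^i)\le m,\qquad\sum_i(H+\omega M)(U^i)\le h,\qquad\sum_iG(U^i)<0 .
$$

If some profile has $H+\omega M<0$, it belongs to $\mathcal W$ by (8). Otherwise every profile has $H+\omega M\le h$. One of them has $G<0$, and it belongs to $\mathcal W$ by (8). Proposition 4 and weak lower semicontinuity of $K$ show that the solution with this profile as datum belongs to $\mathcal A$. ∎

**Proposition 6.** *There are $U\in\mathcal A$ and a Lipschitz path $y:\mathbb R\to\mathbb R^3$ such that $\{U(t,\cdot+y(t)):t\in\mathbb R\}$ is precompact in $\mathcal E$.*

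*Proof.* By Lemma 5, $\mathcal A$ is nonempty and the mass attains its minimum $\mu$ on $\mathcal A$. Since $K>0$ on $\mathcal W$, we have $\mu>0$.

Let $U_k\in\mathcal A$ have mass $\mu$. The limit $U$ from Lemma 5 must also have mass $\mu$. Hence $u_k(0,\cdot+x_k)$ converges strongly in $L^2$, and therefore in $L^4$. By (2), $H(U)\le\liminf H(U_k)$. Furthermore, if $H(U_k)\to H(U)$, the convergence is strong in $\mathcal E$.

It follows that some $U$ minimizes $H$ among the elements of $\mathcal A$ of mass $\mu$. Apply the preceding paragraph to time translates of $U$. Every sequence $U(t_k)$ then has a subsequence that converges in $\mathcal E$ after spatial translations.

Consequently there is $r_0$ such that, for every $t$, some ball $B(x(t),r_0)$ carries mass greater than $3\mu/4$. If $U(t_k,\cdot+x_k)$ converges, then $x(t_k)-x_k$ is bounded. So $\{U(t,\cdot+x(t))\}$ is precompact.

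Since $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-1}$, there is $\tau>0$ such that $\|\rho(t)-\rho(s)\|_{L^1}<\mu/4$ whenever $|t-s|\le\tau$. The two balls then intersect, so $|x(t)-x(s)|\le2r_0$. Let $y$ be the piecewise affine interpolation of $x$ at the times $\tau\mathbb Z$. It is Lipschitz and stays a bounded distance from $x$. ∎

## 4. The compact solution is supersonic

Fix $U$ and $y$ from Proposition 6. From now on $M$, $H$ and $P$ refer to $U$. For $I=[t_1,t_2]$, let $[f]_I$ be the average of $f$ over $I$, and put

$$
c_I=\frac{y(t_2)-y(t_1)}{t_2-t_1}.
$$

We write $o(1)$ for a quantity that tends to zero as $|I|\to\infty$, uniformly in the position of $I$.

**Lemma 7.** *In all three models,*

$$
c_I\cdot P=\big[3H-K-2\|v\|^2\big]_I+o(1), \tag{10}
$$

$$
\big[K-H+\tfrac32\|v\|^2-\tfrac12\|n\|^2\big]_I=o(1). \tag{11}
$$

*In the scalar model, also $Mc_I=2\big[\int j\big]_I+o(1)$.*

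*Proof.* Take $X_1\in C_c^\infty$ with $X_1(x)=x$ for $|x|\le1$. For $R\ge1$, use $X=RX_1((x-y(t))/R)$ in (5).

We have $[A,\Lambda_{x-y}]=2A$. So $[A,\Lambda_X]-2A$ is a second-order differential operator whose coefficients vanish for $|x-y|\le R$. These coefficients and their derivatives are bounded uniformly in $R$. Its quadratic form is therefore bounded by $C\int_{|x-y|\ge R}(|\nabla u|^2+|u|^2)$.

In the electrostatic model, $X\cdot\nabla u_k=\partial_k(X\cdot u)-(\partial_kX)\cdot u$. Since $1-\Pi$ annihilates gradients,

$$
(1-\Pi)\Lambda_Xu=(1-\Pi)\Big(\tfrac12(\operatorname{div}X-3)u-(\nabla X-\mathrm{Id})u\Big).
$$

The projection term in (5) is thus at most $C\|n\|\|u\|_{L^4}\|u\|_{L^4(|x-y|\ge R)}$.

By precompactness, up to an error that tends to zero as $R\to\infty$ uniformly in $t$,

$$
\begin{aligned}
\frac d{dt}\int X\cdot p&=2K+3\langle n,\rho\rangle+\tfrac32\|n\|^2-\tfrac12\|v\|^2-\dot y\cdot P\\
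&=3H-K-2\|v\|^2-\dot y\cdot P .
\end{aligned}
$$

Also $|\int X\cdot p|\le CR$. Averaging over $I$ with $R=|I|^{1/2}$ proves (10). In the scalar model $\rho_t+2\operatorname{div}j=0$, and the same argument applied to $\int X\rho$ proves the last assertion.

For (11), put $\xi=\nabla(R^{-2}-\Delta)^{-1}n$ and $\Theta=-\Delta(R^{-2}-\Delta)^{-1}$. Then $\|\xi\|\le R\|n\|$, $\xi_t=\Theta v$ and $\operatorname{div}\xi=-\Theta n$. Hence

$$
\frac d{dt}\langle\xi,v\rangle=\langle\Theta v,v\rangle-\langle\Theta n,n+\rho\rangle .
$$

The operator $\Theta$ commutes with translations and tends to the identity uniformly on compact subsets of $L^2$. Averaging as before gives $[\|v\|^2-\|n\|^2-\langle n,\rho\rangle]_I=o(1)$. By (2), this is (11). ∎

Linear combinations of (10) and (11) correspond to the family of virial identities in [GN2]. We add one third of (11) to (10) and complete a square:

$$
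-c_I\cdot P=\big[\|n\|\|v\|+\Gamma\big]_I+o(1),\qquad
\Gamma=\tfrac23K-\tfrac83H+\tfrac16\big(\|n\|-3\|v\|\big)^2. \tag{12}
$$

**Lemma 8.** *On $\mathcal W$ we have $\Gamma\ge\frac83(e-h)$.*

*Proof.* It suffices to prove $4K+(\|n\|-3\|v\|)^2\ge16e$. Dividing $H$, $K$ and all the squared norms in (2) by $e$, we may take $e=1$. Write $K=3w^2$ with $w>1$. The claim is clear if $w\ge4/3$, so assume that $\eta=w-1$ lies in $(0,1/3)$.

Let $z=\|\rho\|$. Since $H\le1$, (2) gives

$$
(\|n\|-z)^2+\|v\|^2\le z^2-(6w^2-2).
$$

By Cauchy–Schwarz,

$$
\|n\|-3\|v\|\ge z-\sqrt{10}\,\sqrt{z^2-(6w^2-2)} .
$$

The right side decreases in $z$, and $z\le2w^{3/2}$ by (7). Since $4w^3-6w^2+2=2\eta^2(2w+1)$,

$$
\|n\|-3\|v\|\ge2w^{3/2}-\eta\sqrt{20(2w+1)}\ge2+3\eta-9\eta=2-6\eta>0 .
$$

Therefore $4K+(\|n\|-3\|v\|)^2\ge12(1+\eta)^2+(2-6\eta)^2=16+48\eta^2$. ∎

**Proposition 9.** *There are $\sigma>1$ and $T_0$ such that*

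$$
|y(t)-y(s)|\ge\sigma|t-s|\qquad\text{whenever }|t-s|\ge T_0. \tag{13}
$$

*Proof.* We find a bounded function $q(t)\ge0$ and a number $\delta>0$ such that

$$
[q]_I+\delta+o(1)\le-c_I\cdot P\le|c_I|\,[q]_I+o(1). \tag{14}
$$

This gives $(|c_I|-1)[q]_I\ge\delta/2$ for all long $I$, which implies (13).

*Scalar model.* Take $q=\|n\|\|v\|$. The first inequality in (14) follows from (12) and Lemma 8. The second holds because Lemma 7 gives

$$
c_I\cdot P=\tfrac M2|c_I|^2+c_I\cdot\Big[\int nv\Big]_I+o(1).
$$

*Vector and electrostatic models.* Take $q=\|n\|\|v\|+\sqrt{MK}$. Then $|P|\le q(t)$, which gives the second inequality. For the first, we need a positive lower bound for $\Gamma-\sqrt{MK}$. Recall that $H\le-\omega M$.

In case (a), $\omega>9/64$. Since $\frac23K-\sqrt{MK}\ge-\frac38M$,

$$
\Gamma-\sqrt{MK}\ge\tfrac83\big(\omega-\tfrac9{64}\big)M>0 .
$$

In case (b), $e\ge m/3$. From $H<0$ we have $K<\frac12\|\rho\|^2$, so (7) gives $K\ge\frac{27}4e\ge\frac94M$. Thus $\frac23K\ge\sqrt{MK}$, and $\Gamma-\sqrt{MK}\ge\frac83\omega M>0$. ∎

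## 5. The sound barrier

The next proposition is a form of the Cherenkov effect. It concerns only the acoustic equations.

**Proposition 10.** *Let $\rho\in C(\mathbb R;L^1\cap L^2(\mathbb R^3))$ be nonnegative, with $\int\rho(t)=M>0$ for all $t$. Let $(n,v)\in C(\mathbb R;L^2)$ solve*

$$
n_t+\operatorname{div}v=0,\qquad v_t+\nabla(n+\rho)=0 .
$$

*Suppose that $y$ is Lipschitz and that $\{(\rho,n,v)(t,\cdot+y(t))\}$ is precompact in $L^1\times L^2\times L^2$. Then (13) cannot hold with $\sigma>1$.*

*Proof.* Suppose that (13) holds. Let $\ell$ be the Lipschitz constant of $y$, and put $\tilde\rho(t,z)=\rho(t,y(t)+z)$.

**Step 1: a test wave.** Choose a smooth odd function $F$, supported in $[-1,1]$, with $F\ge0$ on $[0,\infty)$ and $F(r)=r$ for $|r|\le1/2$. Let $\Phi$ be the odd function with $\Phi'(r)=-\int_r^\infty F$. Then $\Phi''=F$, and $\Phi$ is constant on $[1,\infty)$. With $r=|x|$, define

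$$
\psi(s,x)=\frac{\Phi(r+s)+\Phi(r-s)}{2r},\qquad
\chi(s,x)=\frac{F(r+s)+F(r-s)}{2r}.
$$

The function $\psi$ is a smooth finite-energy free wave, with $\psi_{ss}=\Delta\psi=\chi$. It vanishes for $r\le|s|-1$. Hence $\nabla_{s,x}\psi(s)$ is bounded in $L^2$ and tends to zero in $L^\infty$ as $|s|\to\infty$. The formula for $\chi$ gives

$$
\chi=1\ \text{ if }|x|+|s|\le\tfrac12,\qquad\chi\ge0\ \text{ if }|x|\ge|s|,\qquad|\chi|\le\frac C{1+|s|}. \tag{15}
$$

For $L\ge1$, put $\psi_L=L^2\psi(s/L,x/L)$ and $\chi_L=\chi(s/L,x/L)$.

**Step 2: absence of radiation.** Fix $t$, and evaluate $n$, $v$ and $\rho$ at $(t+s,y(t)+x)$. The equations give

$$
\frac d{ds}\int\big(v\cdot\nabla\psi_L-n\,\partial_s\psi_L\big)\,dx=\int\rho\,\chi_L\,dx .
$$

The pair $(n,v)$ is always a translate of an element of one compact subset of $L^2$. That set can be approximated by finitely many functions in $L^1\cap L^2$. By Step 1, the integral on the left therefore tends to zero as $|s|\to\infty$, uniformly in $t$.

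So for each $L$ there is $S\ge L$ such that

$$
J(t):=\int_{-S}^S\!\int\tilde\rho(t+s,z)\,\chi_L\big(s,\,z+y(t+s)-y(t)\big)\,dz\,ds\le1\qquad\text{for all }t. \tag{16}
$$

Write $J=J_+-J_-$, using the positive and negative parts of $\chi_L$. Below, $x=z+y(t+s)-y(t)$.

**Step 3: the positive part.** For large $L$, precompactness gives $\int_{|z|\le L/4}\tilde\rho\ge M/2$ at all times. If $|z|\le L/4$ and $|s|\le L/(4(1+\ell))$, then $|x|+|s|\le L/2$. By (15),

$$
J_+(t)\ge\frac{ML}{4(1+\ell)}. \tag{17}
$$

**Step 4: the negative part.** The times $|s|\le T_0$ contribute at most $CMT_0$. If $|s|\ge T_0$ and $\chi_L(s,x)<0$, then $|x|<|s|$. By (13) and the Lipschitz bound,

$$
(\sigma-1)|s|\le|z|\le(1+\ell)|s| .
$$

For fixed $z$, the integral of $L/(L+|s|)$ over this range of $s$ is at most $C\min(|z|,L)$, with $C=C(\sigma,\ell)$.

Now average over $t\in[0,S]$, substitute $t'=t+s\in[-S,2S]$, and integrate in $s$ first. This gives

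$$
\frac1S\int_0^SJ_-(t)\,dt\le CMT_0+C\sup_{t'}\int\tilde\rho(t',z)\min(|z|,L)\,dz .
$$

The densities $\tilde\rho(t')$ are uniformly tight, so the right side is $o(L)$ as $L\to\infty$. This contradicts (16) and (17). ∎

Propositions 9 and 10 contradict each other for the solution of Proposition 6. **This proves Theorems 1 and 2.**

## 6. Finite-time blow-up in two dimensions

We use the standard local theory in the energy space ([BC] on the plane, [Ki] on tori). On compact time intervals, energy solutions are limits of smooth solutions. In particular $M$ and $H$ are conserved, and (5) and (6) hold.

Write $Q=Q_2$, so that $\|\nabla Q\|^2=M_2$ and $\|Q^2\|^2=2M_2$. We use two known facts on $\mathbb R^2$ [We, Kw, HK].

- For $f\in H^1$, $\ \frac12\|f\|_{L^4}^4\le M_2^{-1}\|f\|^2\|\nabla f\|^2$.
- If $f_k\ge0$, $\limsup\|f_k\|^2\le M_2$, $\limsup\|\nabla f_k\|^2\le M_2$ and $\liminf\|f_k\|_{L^4}^4\ge2M_2$, then a subsequence converges to $Q$ in $H^1$ after translations.

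Given $\lambda>0$ and $y\in\Omega$, in this section we write $\tilde f(z)=\lambda^2f(y+\lambda z)$. On a torus, we restrict $f$ to the fundamental rectangle centred at $y$ and extend it by zero.

**Lemma 11.** *For each $\eta>0$ there are $\varepsilon>0$ and $K_0$, with $K_0=0$ on the plane, such that the following holds. If $M\le M_2+\varepsilon$, $H<0$ and $K\ge K_0$, then for some $\lambda$ and $y$,*

$$
|\lambda^2K-M_2|+\|\tilde\rho-Q^2\|_{L^1\cap L^2}+\|\tilde n+Q^2\|+\|\tilde v\|\le\eta. \tag{18}
$$

*Proof.* It suffices to consider a sequence with $H_k<0$, $\limsup M_k\le M_2$ and, on a torus, $K_k\to\infty$. Define $\lambda_k$ by $\lambda_k^2K_k=M_2$. By (2), $\|\rho_k\|^2>2K_k$.

On the plane, apply the second fact above to $\lambda_k|u_k|(\lambda_k\cdot)$. It gives $\tilde\rho_k\to Q^2$ in $L^1\cap L^2$ along a subsequence, for suitable $y_k$.

On a torus, first multiply $|u_k|$ by a cutoff $\theta_k$ supported in a fundamental rectangle and equal to one except within distance $K_k^{-1/4}$ of its boundary. Averaging over the position of the rectangle, we can arrange

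$$
\|\theta_ku_k\|_{L^4}^4\ge(1-o(1))\|u_k\|_{L^4}^4,\qquad\|\nabla(\theta_ku_k)\|\le K_k^{1/2}+CK_k^{1/4}.
$$

The same fact now applies to the cut-off functions. Their limit accounts for all of the rescaled $L^2$ and $L^4$ norms, so again $\tilde\rho_k\to Q^2$ in $L^1\cap L^2$.

In both cases, (2) gives $\|\tilde n_k+\tilde\rho_k\|^2+\|\tilde v_k\|^2\le\|\tilde\rho_k\|^2-2M_2\to0$. ∎

On a torus, $H\le-C_*$ implies $2C_*\le\|\rho\|^2\le CM(K+M)$. So if $\varepsilon_*$ is small and $C_*$ is large, Lemma 11 applies at every time, with $\eta$ as small as we wish. On a torus, $\lambda$ is then also as small as we wish.

**Lemma 12 (choice of centre).** *Given a small $\eta>0$, let $\varepsilon_*$ be small enough and $C_*$ large enough. Then there are $C^1$ functions $\lambda(t)$ and $y(t)$ satisfying (18) and*

$$
|\dot y|\le C\lambda\|v\|\le C\eta,\qquad\dot y\cdot\int nv\ge-\tfrac18\|v\|^2. \tag{19}
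$$

*The constant $C$ is absolute.*

*Proof.* For $i=1,2$, let $g_i$ be the gradient part of the field $Q^2\mathbf e_i$. By Plancherel's theorem and radial symmetry,

$$
\langle g_i,Q^2\mathbf e_k\rangle=\tfrac12\|Q^2\|^2\delta_{ik}=M_2\delta_{ik}.
$$

Fix a small $\epsilon_0>0$. Choose odd functions $Z_i,W_i\in C_c^\infty(\mathbb R^2)$ with

$$
\|\nabla Z_i-g_i\|+\|\nabla^\perp W_i-(Q^2\mathbf e_i-g_i)\|\le\epsilon_0 .
$$

Also fix an even $Z_0\in C_c^\infty$ with $\int Q^2z\cdot\nabla Z_0=M_2$. By parity, the linear map

$$
(a_0,a)\in\mathbb R\times\mathbb R^2\ \longmapsto\ \Big(\int Q^2(a_0z+a)\cdot\nabla Z_i\Big)_{i=0,1,2}
$$

equals $M_2\,\mathrm{Id}+O(\epsilon_0)$.

Apply Lemma 11 with a tolerance much smaller than $\eta$. By the inverse function theorem, there is a unique small adjustment of its parameters for which

$$
\int(\tilde n+Q^2)Z_i=0,\qquad i=0,1,2, \tag{20}
$$

and (18) still holds. Any two pairs satisfying (18) are close relative to $\lambda$, so the adjusted pair does not depend on the initial choice. The left side of (20) is $C^1$ in $(t,\lambda,y)$, because $n_t=-\operatorname{div}v$. Hence $\lambda$ and $y$ are $C^1$.

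Differentiating (20) gives

$$
\int\tilde v\cdot\nabla Z_i=\int\tilde n\,(\dot\lambda z+\dot y)\cdot\nabla Z_i .
$$

For $\eta$ small depending on $\epsilon_0$, this yields $|\dot\lambda|+|\dot y|\le C\|\tilde v\|=C\lambda\|v\|$. Since $v$ is curl-free, $\int\tilde v\cdot\nabla^\perp W_i=0$. Therefore, for $i=1,2$ and up to errors $O(\epsilon_0\|\tilde v\|)$,

$$
M_2\dot y_i=-\int\tilde v\cdot\nabla Z_i=-\int Q^2\tilde v_i=\int\tilde n\tilde v_i .
$$

It follows that

$$
\dot y\cdot\int\tilde n\tilde v\ge M_2|\dot y|^2-C\epsilon_0|\dot y|\|\tilde v\|\ge-C\epsilon_0^2\|\tilde v\|^2 .
$$

Divide by $\lambda^2$ and choose $\epsilon_0$ small. ∎

### Proof of Theorem 3

Choose a smooth nonincreasing $g:[0,\infty)\to[0,1]$ with $g(r)=1-r^2$ near zero, $g=0$ for $r\ge10$, and $|rg'|\le1$. For a Lipschitz radius $R(t)>0$, put

$$
X=(x-y)\,g\Big(\frac{|x-y|}R\Big),\qquad b=\min\Big(1,\frac{|x-y|}R\Big),
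$$

$$
Y=-\int X\cdot p,\qquad\mathcal G=\|v\|^2+\|bn\|^2+\|b\nabla u\|^2 .
$$

On a torus we require $R\le R_\Omega$, where $10R_\Omega$ is less than the injectivity radius. Constants below depend only on $\Omega$.

We have $|X|/R+|\partial_RX|\le Cb$, and $\int b|p|\le C(\mathcal G+1)$. In particular,

$$
|Y|\le CR(\mathcal G+1). \tag{21}
$$

**The virial terms.** The matrix $D=\mathrm{Id}-\nabla X$ is symmetric, with eigenvalues $1-g$ and $1-g-rg'$, where $r=|x-y|/R$. Both are comparable to $b^2$, and they differ by at most one. By (5) and (6),

$$
\begin{aligned}
Y'={}&-2H+\|v\|^2+\int\Big(2\operatorname{Re}D\nabla\bar u\cdot\nabla u+Dv\cdot v+\tfrac12\operatorname{tr}D\,(n^2+2n\rho-|v|^2)\Big)\\
&+\int(\nabla X\,\dot y)\cdot p-\dot R\int\partial_RX\cdot p+O(R^{-2}).
\end{aligned}\tag{22}
$$

Here $Dv\cdot v-\frac12\operatorname{tr}D\,|v|^2\ge-\frac12|v|^2$ and $n^2+2n\rho\ge\frac12n^2-2\rho^2$. So the first line of (22) is at least

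$$
2|H|+\tfrac12\|v\|^2+c\|bn\|^2+c\|b\nabla u\|^2-C\|b\rho\|^2 .
$$

**The quartic term.** For a constant $L$, write $b\le L\lambda/R+(b-L\lambda/R)_+$. The second summand vanishes for $|x-y|\le L\lambda$ and has Lipschitz constant at most $1/R$. Use $\|\rho\|\le C/\lambda$ for the first summand. For the second, use $\|f\|\le C\|\nabla f\|_{L^1}$, with an additional term $C\|f\|_{L^1}$ on a torus. This gives

$$
\|b\rho\|\le\frac{C(L+1)}R+C\Big(\int_{|x-y|>L\lambda}\rho\Big)^{1/2}\|b\nabla u\| .
$$

By (18), the last integral is at most $\int_{|z|>L}Q^2+\eta$. Fix $L$ large and take $\eta$ small. Then $C\|b\rho\|^2\le\frac c2\|b\nabla u\|^2+CR^{-2}$.

**The motion of the centre.** By (19),

$$
\int(\nabla X\,\dot y)\cdot nv=\dot y\cdot\int nv-\int D\dot y\cdot nv\ge-\tfrac18\|v\|^2-C\eta\,\mathcal G,
$$

and

$$
\Big|\int(\nabla X\,\dot y)\cdot j\Big|\le\tfrac18\|v\|^2+C\lambda^2\|j\|_{L^1}^2 .
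$$

Put $\beta=M-M_2$ on the plane and $\beta=1$ on a torus. We claim that $\lambda^2\|j\|_{L^1}^2\le C\beta$. On a torus this follows from $\|j\|_{L^1}^2\le MK$ and (18). On the plane we use a variant of Banica's inequality [Ba]. Negative energy gives $K<(M/M_2)\|\nabla|u|\|^2$, so

$$
\|j\|_{L^1}^2\le M\int_{u\ne0}\frac{|j|^2}\rho=M\big(K-\|\nabla|u|\|^2\big)\le(M-M_2)K .
$$

Combining these estimates and fixing $\eta$ small, we obtain

$$
Y'\ge2|H|-C\beta+c\,\mathcal G-CR^{-2}-C|\dot R|(\mathcal G+1). \tag{23}
$$

**Conclusion.** We now follow [Li]. Suppose that $T_+=\infty$. First keep $R=R_0$ fixed, with $R_0=R_\Omega$ on a torus and $R_0$ large on the plane. If $C_*$ is large enough, (23) gives $Y'\ge|H|$. Thus $Y(t)\to\infty$.

Starting from a late time $t_0$, take instead $R(t)=R_0-\kappa(t-t_0)$. For all small $\kappa>0$, (21) and (23) give

$$
Y'\ge c_1|Y|/R-C_1R^{-2}.
$$

Here $c_1,C_1>0$ are independent of $\kappa$ and $t_0$, and $C_1$ may depend on $R_0$. Fix such a $\kappa\le c_1/2$. Then

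$$
(RY)'\ge\frac{\frac12c_1|RY|-C_1}R .
$$

Choose $t_0$ with $R_0Y(t_0)>2C_1/c_1$. Then $RY$ is positive and increasing on $[t_0,t_0+R_0/\kappa)$. But the solution is bounded in $\mathcal E$ on the closure of this interval, so (21) forces $RY\to0$ at its right endpoint. This contradiction proves Theorem 3. ∎

## Appendix. Proof of Proposition 4

We use a normal form, as in [GN1]. The group $e^{-itA}$ satisfies the usual Strichartz estimates, because it acts as a Schrödinger group on each Helmholtz component. On $[0,\tau]$ with $\tau\le1$, let

$$
\mathcal Z=L^\infty_tH^1\cap L^{8/3}_tW^{1,4}.
$$

**A bilinear estimate.** Suppose that $a,q\in L^\infty_tL^2$ satisfy $a_t=-\operatorname{div}q$. Let $\phi$ solve $i\phi_t=A\phi+\Pi(aw)$ with $\phi(0)=0$. We claim that

$$
\|\phi\|_{\mathcal Z}\le\epsilon(\tau)\,\|(a,q)\|_{L^\infty L^2}\big(\|w\|_{\mathcal Z}+\|w_t\|_{L^{8/3}W^{-1,4}}\big), \tag{24}
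$$

where $\epsilon(\tau)\to0$ as $\tau\to0$.

Use inhomogeneous Littlewood–Paley pieces at dyadic frequencies $N$. For large $N_0$, define

$$
\mathcal B(a,w)=\sum_{N\ge N_0}a_Nw_{\le N/16},\qquad\mathcal R=aw-\mathcal B(a,w).
$$

Each summand of $\mathcal B$ has frequency comparable to $N$. We have

$$
\begin{aligned}
\|\mathcal R\|_{W^{1,4/3}}&\le C_{N_0}\|a\|\|w\|_{W^{1,4}},\\
\|\mathcal B(a,w)\|_{H^{-1}}&\le CN_0^{-1/2}\|a\|\|w\|_{H^1},\\
\|\mathcal B(a,w)\|_{W^{-1,4}}&\le CN_0^{-1/4}\|a\|\|w\|_{L^\infty},\\
\|\mathcal B(\operatorname{div}q,w)\|_{H^{-1}}&\le C\|q\|\|w\|_{L^\infty},\\
\|\mathcal B(a,f)\|_{W^{-1,4/3}}&\le C\|a\|\|f\|_{W^{-1,4}}.
\end{aligned}
$$

The first is the standard estimate for low–high and high–high paraproducts. The second and third follow from Bernstein's inequality, and the fourth from orthogonality. The fifth follows from the square function estimate and the maximal bound

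$$
\big\|\sup_NN^{-1}|f_{\le N/16}|\big\|_{L^4}\le C\|f\|_{W^{-1,4}}.
$$

The function $\phi^\sharp=\phi+A^{-1}\Pi\mathcal B(a,w)$ satisfies

$$
i\phi^\sharp_t-A\phi^\sharp=\Pi\mathcal R+iA^{-1}\Pi\big(\mathcal B(a,w_t)-\mathcal B(\operatorname{div}q,w)\big).
$$

Apply the Strichartz estimate with the right side in $L^1H^1+L^{8/5}W^{1,4/3}$. This gives (24) with constant $CN_0^{-1/4}+C_{N_0}\tau^{1/4}$. Choosing first $N_0$ and then $\tau$ proves the claim.

We also have the elementary bounds

$$
\|Aw+\Pi(aw)\|_{W^{-1,4}}\le C(1+\|a\|)\|w\|_{W^{1,4}},\qquad
\|\nabla(\bar w\cdot w')\|_{L^1L^2}\le C\tau^{5/8}\|w\|_{\mathcal Z}\|w'\|_{\mathcal Z}. \tag{25}
$$

The first uses $\|\Pi(aw)\|_{W^{-1,4}}\le C\|a\|\|w\|_{L^\infty}$.

**Existence.** Let $J_k$ be convolution with an even mollifier of width $1/k$. In (1), replace $nu$ by $(J_kn)u$ and $\rho$ by $J_k\rho$. The regularized nonlinearities are locally Lipschitz on $\mathcal E$. The resulting solutions $U_k$ conserve the mass, and they conserve the energy with interaction term $\langle J_kn,\rho\rangle$.

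Estimates (24) and (25), with the acoustic energy inequality, bound $U_k$ in $\mathcal Z\times L^\infty L^2$ for a time $\tau$ depending only on the norm of the datum. Their time derivatives are bounded in $H^{-1}$. A subsequence therefore converges weakly in $\mathcal E$ at each time, with $u_k$ converging in $C_tL^4_{\rm loc}$. The limit solves (1) and obeys the same bounds.

**Uniqueness, continuity and conservation.** Let $U$ be any solution in $\mathcal Z\times L^\infty L^2$ with the same datum. By (25), $\nabla\rho\in L^1L^2$, so $(n,v)\in C_tL^2$. Write

$$
(J_kn_k)u_k-nu=(J_kn_k)(u_k-u)+(J_kn_k-n)u,
$$

and apply (24) to both terms, using the equations and (25) to bound the time derivatives. After decreasing $\tau$ in terms of the norms, we obtain

$$
\|U_k-U\|_{\mathcal Z\times L^\infty L^2}\le C\|(1-J_k)(n,v)\|_{L^\infty L^2}+C\|(1-J_k)\nabla\rho\|_{L^1L^2}\to0 .
$$

This proves local uniqueness, continuity in $\mathcal E$, and conservation of $M$ and $H$. Iteration gives the maximal solution.

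**Weak continuity.** Apply the compactness argument above to a sequence of exact solutions with weakly convergent data. Every subsequential limit lies in the uniqueness class, so it is the solution with the limiting datum. This gives weak convergence on a time interval depending only on the uniform bound. The bound passes to the limit, so the argument can be repeated on successive intervals in both time directions. ∎
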